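# Learning multivariate log-concave densities at the optimal rate in cubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge2$, we give an algorithm that takes $n$ samples from an arbitrary distribution on $\mathbb R^d$, uses $O_d(n^3)$ arithmetic operations, and returns a density with total variation error at most $3\,\mathrm{OPT}+O_d(n^{-2/(d+4)})$. Here $\mathrm{OPT}$ is the distance from the distribution to the log-concave class. This proves the conjecture of Diakonikolas, Kane and Stewart that the minimax rate is $n^{-2/(d+4)}$. It also closes the gap between efficient and unrestricted estimators: $O_d(\varepsilon^{-(d+4)/2})$ samples suffice for accuracy $\varepsilon$, whereas previous polynomial-time guarantees needed about $\varepsilon^{-(d+1)}$ samples even without contamination. Parts of the proof resemble the multiresolution residuals and approximate source conditions of Grasmair, Li and Munk.

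## 1. Introduction

Write $\mathrm{TV}(P,Q)=\sup_A|P(A)-Q(A)|$. We identify a density with its measure, so $g(A)=\int_Ag$.

How many samples are needed to learn a log-concave density on $\mathbb R^d$ to total variation error $\varepsilon$, and can an efficient algorithm manage with that many? For $d=1$ the answer is $\Theta(\varepsilon^{-5/2})$, attained efficiently and robustly [CDSS, ADLS]. For fixed $d\ge2$, the best results we know of are the following.

| Work | Samples | Polynomial time | Robustness |
|---|---|---|---|
| Diakonikolas–Kane–Stewart [DKS] | $\tilde O(\varepsilon^{-(d+5)/2})$ | not known | $3\,\mathrm{OPT}+\varepsilon$ |
| Kur–Dagan–Rakhlin [KDR] | $O(\varepsilon^{-(d+4)/2}\log^{d(d+1)/2}\frac1\varepsilon)$ | not known | not stated |
| De–Long–Servedio [DLS] | $\tilde O(\varepsilon^{-(d+2)})$ | yes | Huber contamination |
| Maximum likelihood [KS, KDR, ADSSV], through its Hellinger rate | $\tilde O(\varepsilon^{-(d+1)})$ | yes | none |
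| **This paper** | $O(\varepsilon^{-(d+4)/2})$ | yes | $3\,\mathrm{OPT}+\varepsilon$ |

Two problems remained.

1. **The exact rate.** [DKS] conjectured that the minimax risk is $\Theta_d(n^{-2/(d+4)})$. [KDR] proved the lower bound: for $d\ge2$ and large $n$, every estimator has expected total variation error at least $c^dn^{-2/(d+4)}$ on some log-concave density. Their upper bound is larger by a factor $(\log n)^{d(d+1)/(d+4)}$.
2. **Sample-optimal computation.** [DKS] asked for an efficient algorithm. [DLS] gave one whose sample size is about the square of the optimum, and described the loss as a computational–statistical tradeoff. For every $d\ge3$, the efficient guarantees above lose a power of $1/\varepsilon$.

We settle both, for a larger class. Put $D=d+1$. Let $\mathcal C$ be the set of probability densities $f$ on $\mathbb R^d$ for which
$$G=f^{-1/D}:\mathbb R^d\to(0,\infty]$$
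is convex and lower semicontinuous. This class is affine invariant. It contains every upper semicontinuous log-concave density, because $e^{\varphi/D}$ is convex when $\varphi$ is. It also contains all multivariate Student densities with at least one degree of freedom.

**Theorem 1.** *For each $d\ge2$ there are a constant $C_d$ and a randomized algorithm with the following property. Given $n$ independent samples from any probability measure $P$ on $\mathbb R^d$, it performs at most $C_dn^3$ arithmetic operations and outputs a probability density $\hat f$. For every $f\in\mathcal C$, with probability at least $1-1/n$,*
$$\mathrm{TV}(\hat f,f)\le 2\,\mathrm{TV}(P,f)+C_d\,n^{-2/(d+4)}.$$

The triangle inequality and the lower bound of [KDR] give:

**Corollary 2.** *Let $\mathrm{OPT}=\inf_{f\in\mathcal C}\mathrm{TV}(P,f)$. With $n=O_d(\varepsilon^{-(d+4)/2})$ samples, the algorithm achieves $\mathrm{TV}(\hat f,P)\le3\,\mathrm{OPT}+\varepsilon$ with probability at least $1-1/n$. The minimax total variation risk is $\Theta_d(n^{-2/(d+4)})$, both over the log-concave densities and over $\mathcal C$.*

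The algorithm needs no knowledge of $\mathrm{OPT}$, location or scale. We count operations on real numbers, including floors and uniform random draws. The output can be evaluated at a point in $O_d(n)$ operations. As in [DLS], it need not be log-concave. We do not optimize the dependence of the constants on $d$.

### Method

Grasmair, Li and Munk [GLM], building on Nemirovski [N], fit a regression function by controlling the sums of its residuals over local test sets $B$. Their analysis uses an *approximate source condition*. The truth is replaced by a coarse spline, for which the relevant dual element is a combination $\sum c_B\mathbf 1_B$ with small dual multiresolution norm $\sum|c_B|\sqrt{n(B)}$, where $n(B)$ counts the design points in $B$. The rate comes from balancing this norm against the approximation error.

Our argument resembles theirs, with two differences.

* The spline approximates the Minkowski gauge of the epigraph of $G$. The gauge is convex and Lipschitz even when $f$ has jumps. The dual element is the indicator of the set where a candidate exceeds the spline density. It splits into one simple test set per piece (Lemma 6) and has small dual norm (Lemma 7).
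* We add the local residuals instead of taking their maximum, and let the test sets move with the candidate. This avoids logarithms, gives robustness, and allows dynamic programming.

The comparison argument goes back to Yatracos [Y, DL]. Candidate-dependent tests appear in [MS], and dynamic programming for univariate densities in [CDSS]. The convex set in Lemma 3 is a standard lifting in the spirit of Borell [B].

**Conventions.** $|x|$ is the maximum norm. Constants $c,C$, and those in $O(\cdot)$, depend only on $d$ and on a parameter $\beta$, which is eventually fixed in terms of $d$. We assume $n$ is large, since small $n$ is covered by enlarging $C_d$. Put
$$T=\lfloor n^{1/(d+4)}\rfloor,\qquad h=1/T.$$

## 2. Gauge coordinates

For $0<\beta\le2^{-d}$, let
$$\mathcal C(\beta)=\{f\in\mathcal C: f\ge\beta\text{ on }[-1,1]^d\}.$$
For an invertible affine map $\Phi$, let $f_\Phi=|\det\Phi|\,f\circ\Phi$. This is the density of $\Phi^{-1}X$ when $X\sim f$.

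**Lemma 3.**

*(a) There is $\beta_0=\beta_0(d)>0$ such that every $f\in\mathcal C$ has $f_\Phi\in\mathcal C(\beta_0)$ for some $\Phi$.*

*(b) If $f\in\mathcal C(\beta)$, then $G(x)\ge c(1+|x|)$ for all $x$.*

*Proof.* Consider
$$K=\{(\lambda x,\lambda):\lambda>0,\ \lambda G(x)\le1\}\subset\mathbb R^D.$$
It is convex, because the perspective $(u,\lambda)\mapsto\lambda G(u/\lambda)$ is convex. Its volume is $\int\!\int_0^{1/G(x)}\lambda^d\,d\lambda\,dx=1/D$. In particular it is bounded.

(a) By John's theorem, $K$ contains an open ellipsoid of volume at least $c$. Let $\lambda$ be the last coordinate of its centre. The ellipsoid lies between heights $0$ and $2\lambda$, so its central horizontal section has $d$-volume at least $c/\lambda$. Scaling this section by $1/\lambda$ gives an ellipsoid in $\mathbb R^d$ of volume at least $c\lambda^{-D}$ on which $f\ge\lambda^D$. It contains a parallelepiped of comparable volume. Let $\Phi$ map $[-1,1]^d$ onto that parallelepiped.

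(b) $K$ contains the pyramid $\{(\lambda x,\lambda):|x|\le1,\ 0<\lambda\le\beta^{1/D}\}$, and hence a fixed ball. A convex set of volume $1/D$ containing that ball lies in a fixed bounded set. Finally, $(x,1)/G(x)\in K$ whenever $G(x)<\infty$. ∎

Until Section 6, assume $f\in\mathcal C(\beta)$. Put $\gamma=2\beta^{-1/D}\ge2$ and
$$E=\{(x,z):G(x)\le\gamma+z\},\qquad S_f(v)=\inf\{s>0:v/s\in E\}.$$
The set $E$ is closed and convex, and contains $[-1,1]^d\times[-1,\infty)$. Hence its gauge $S_f$ is convex, satisfies $0\le S_f(v)\le|v|$, is $1$-Lipschitz, and is nonincreasing in its last coordinate. For $s>0$,
$$S_f(w,b)\le s\iff G(w/s)\le\gamma+b/s. \tag{1}$$

Let $W=\{w\in\mathbb R^d:|w|=1\}$. There is a constant $c_0\in(0,1/2]$ such that
$$\gamma S_f(w,b)+b\ge c_0(1+|b|)\qquad(w\in W,\ b\in\mathbb R). \tag{2}$$
Indeed, for $s>S_f(w,b)$, (1) and Lemma 3(b) give $\gamma s+b\ge c(1+s)$. If $b\ge0$, the left side is also at least $b$. If $b<0$, its positivity gives $s>|b|/\gamma$. In both cases (2) follows on letting $s\downarrow S_f(w,b)$.

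For $x\ne0$ we always write
$$w=x/|x|,\qquad s=1/|x|.$$
Then $dx=s^{-d-1}\,ds\,dw$, where $dw$ is surface measure on $W$.

A **profile** is a measurable function $S:W\times[-T,T]\to[0,\infty)$ that is continuous and nonincreasing in $b$ and satisfies $\gamma S(w,b)+b\ge c_0(1+|b|)$. The restriction of $S_f$ is a profile. For a profile $S$ and $x\neq0$, define
$$b_S(x)=\min\{b\in[-T,T]:S(w,b)\le s\},\qquad g_S(x)=\bigl(\gamma+|x|\,b_S(x)\bigr)^{-D},$$
with $b_S(x)=T$ if the set is empty.

**Lemma 4.**

*(a) Every profile satisfies*
$$\gamma+|x|b_S(x)\ge c\bigl(1+|x|(1+|b_S(x)|)\bigr). \tag{3}$$
*Consequently $\int_{\{|b_S|\ge t\}}g_S\le C(1+t)^{-d}$ for $t\ge0$.*

*(b) $\|f-g_{S_f}\|_1\le Ch^2$.*

*(c) If $S\le S'$ are profiles, then*
$$\|g_S-g_{S'}\|_1\le C\int_W\int_{-T}^T\frac{S'(w,b)-S(w,b)}{(1+|b|)^{d+2}}\,db\,dw.$$

*Proof.* (a) Either $s\ge S(w,b_S)$ or $b_S=T$. In both cases $\gamma s+b_S\ge c_0(1+|b_S|)$. Also $\gamma s+b_S\ge\gamma s-|b_S|$. Together these give $\gamma s+b_S\ge c(1+s+|b_S|)$. Multiplying by $|x|$ gives (3). The integral is then at most
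$$C\int(1+|x|(1+t))^{-d-1}dx\le C(1+t)^{-d}.$$

(b) Put $b_f(x)=(G(x)-\gamma)/|x|$, so that $f=(\gamma+|x|b_f)^{-D}$. By (1), $b_{S_f}$ is $b_f$ truncated to $[-T,T]$. Thus $f=g_{S_f}$ where $|b_f|\le T$.

Where $b_f$ is finite, (1) and (2) give $\gamma s+b_f\ge c_0(1+|b_f|)$, and elsewhere $f=0$. So the proof of (a) also applies to $f$ and $b_f$. Hence both $f$ and $g_{S_f}$ have integral at most $CT^{-d}\le Ch^2$ over $\{|b_f|>T\}$.

(c) We have $b_S\le b_{S'}$. For $b\in[-T,T)$, the condition $b_S\le b<b_{S'}$ is equivalent to $S(w,b)\le s<S'(w,b)$. Differentiating $(\gamma+b/s)^{-D}$ in $b$ therefore gives
$$g_S(x)-g_{S'}(x)=D\int_{-T}^T\mathbf 1\{S(w,b)\le s<S'(w,b)\}\,\frac{s^{d+1}}{(\gamma s+b)^{d+2}}\,db.$$
Integrate against $s^{-d-1}ds\,dw$, and use $\gamma s+b\ge c_0(1+|b|)$ for $s\ge S(w,b)$. ∎

## 3. A finite family of splines

Divide each facet of $W$ into grid cubes of side $h$, and triangulate each cube using its own vertices. This gives $O(h^{1-d})$ simplices $\omega$, each with $d$ vertices. Assign shared boundary points by a fixed rule, so that the simplices partition $W$. The **sector** of $\omega$ is $\{x\ne0:w\in\omega\}$.

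Fix $\omega$ with vertices $w_1,\dots,w_d$, and extend the list by $w_{j+d}=w_j$. Put $N=2dT^2$ and
$$z_j=-T+h\lfloor(j-1)/d\rfloor,\qquad v_j=(w_j,z_j)\qquad(1\le j\le N+d).$$
For $0\le k\le N$, let $p_k$ be the affine function on $\omega$ whose graph passes through $v_{k+1},\dots,v_{k+d}$. Passing from $p_{k-1}$ to $p_k$ raises one vertex by $h$. So
$$-T=p_0\le p_1\le\dots\le p_N=T.$$
The region between the graphs of $p_{k-1}$ and $p_k$ is the simplex $\sigma_k=\operatorname{conv}(v_k,\dots,v_{k+d})$, which we call a **cell**. The cells $\sigma_1,\dots,\sigma_N$ triangulate $\bar\omega\times[-T,T]$, and each lies in one grid cube of side $h$.

A **window** for $\sigma_k$ is a vector $a=(a_k,\dots,a_{k+d})$ such that:

1. each entry satisfies $a_j+h^3z_j\in h^2\mathbb Z$, $\ 0<a_j\le T+4$, and $\gamma a_j+z_j\ge c_0(1+|z_j|)$;
2. consecutive entries differ by at most $5h$;
3. $a_{k+d}<a_k$.

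There are $O(h^{-3})$ choices for the first entry and $O(h^{-1})$ for each later one. So a cell has $O(h^{-d-3})$ windows. Let $L_a(w,b)$ be the affine function taking the value $a_j$ at $v_j$. By condition 3, it is strictly decreasing in $b$.

The **model** $\mathcal M$ consists of all functions $S$ obtained as follows. In each sector, choose a sequence $a_1,\dots,a_{N+d}$ in which every block $(a_k,\dots,a_{k+d})$ is a window, and interpolate affinely on the cells. No compatibility between sectors is required.

Every $S\in\mathcal M$ is a profile and is strictly decreasing in $b$. The inequality in condition 1 extends from the vertices to the cells because $|b|$ is convex. The model depends only on $d$, $\beta$ and $n$.

**Lemma 5.** *For each $f\in\mathcal C(\beta)$ there is $S^*\in\mathcal M$ such that $g^*=g_{S^*}$ satisfies $\|f-g^*\|_1\le C_1h^2$, where $C_1=C_1(d,\beta)$.*

*Proof.* Take
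$$a_j=h^2\lceil S_f(v_j)/h^2\rceil+2h^2-h^3z_j.$$
Then $h^2\le a_j-S_f(v_j)\le4h^2$. Condition 1 follows from (2) and $S_f(v_j)\le T$. Condition 2 follows from $|v_{j+1}-v_j|\le h$ and the Lipschitz bound. Condition 3 follows from the monotonicity of $S_f$ and the term $-h^3z_j$. So these values define some $S^*\in\mathcal M$.

Let $I$ denote affine interpolation on the cells. By convexity,
$$0\le S^*-S_f\le4h^2+(IS_f-S_f). \tag{4}$$

Fix a facet of $W$. Identify the product of its affine hull and the $b$-axis with $\mathbb R^d$, and let $U$ be the restriction of $S_f$ to this space. For a grid cube $Q$ of side $h$ and centre $o$, put
$$\Delta_Q=\sum_{i=1}^d\bigl[U(o+dh\,e_i)+U(o-dh\,e_i)-2U(o)\bigr].$$
Let $\ell$ be a supporting affine function of $U$ at $o$. The convex function $U-\ell$ is nonnegative, and its values at the points $o\pm dh\,e_i$ sum to $\Delta_Q$. The convex hull of these points contains $Q$. Hence $0\le U-\ell\le\Delta_Q$ on $Q$, and so $IU-U\le\Delta_Q$ on $Q$.

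Along a row of cubes in direction $e_i$, with centres $o_j$, the $i$-th bracket equals $\delta_{j+d}-\delta_j$. Here $\delta_j=U(o_j)-U(o_j-dh\,e_i)$ and $|\delta_j|\le dh$. The sum along the row thus telescopes to at most $2d^2h$.

A unit cube with integer corners has $h^{1-d}$ rows in each direction. The integral of $IU-U$ over it is therefore at most
$$h^d\cdot d\cdot h^{1-d}\cdot2d^2h=2d^3h^2.$$
The weights $(1+|b|)^{-d-2}$ are summable over these unit cubes. So (4) and Lemma 4(c) give $\|g_{S_f}-g^*\|_1\le Ch^2$. Now apply Lemma 4(b). ∎

### Pieces and test sets

Each $S\in\mathcal M$ partitions each sector into **pieces**:
$$\Pi_0=\{b_S=-T\},\qquad \Pi_{N+1}=\{b_S=T\},$$
$$\Pi_k=\{b_S>-T,\ \ p_{k-1}(w)\le b_S<p_k(w)\}\qquad(1\le k\le N).$$
The total number of pieces, counting empty ones, is $M=O(h^{-d-1})$. Attach $\Pi_k$ to $\sigma_k$ for $1\le k\le N$, attach $\Pi_0$ to $\sigma_1$, and attach $\Pi_{N+1}$ to $\sigma_N$. For $x$ in a piece, $(w,b_S(x))$ lies in the attached cell. We record two facts.

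**(Locality.)** A piece, and the function $b_S$ on it, depend only on the window $a$ of $S$ at the attached cell.

To see this, note that for $-T<b<T$ we have $b_S(x)=b$ exactly when $S(w,b)=s$. Let $\tilde b$ solve $L_a(w,\tilde b)=s$. Then for $1\le k\le N$,
$$\Pi_k=\{\tilde b>-T,\ p_{k-1}(w)\le\tilde b<p_k(w)\},$$
and $b_S=\tilde b$ there. Likewise $\Pi_0=\{s\ge L_a(w,-T)\}$ and $\Pi_{N+1}=\{s\le L_a(w,T)\}$.

**(Linearity.)** On each piece, $b_S$ is an affine function of $(w,s)$. Since $|x|$ is linear on a sector, multiplying an affine function of $(w,s)$ by $|x|$ gives an affine function of $x$. So each piece is, up to a null set, a polyhedron with $O(1)$ facets, and $g_S=\ell^{-D}$ on it for some affine $\ell$.

For a piece $\Pi$ of $S$ and any window $a'$ of the attached cell, define the **test set**
$$B(\Pi,a')=\{x\in\Pi:L_{a'}(w,b_S(x))>s\}.$$
By linearity, it is the intersection of $\Pi$ with an open half-space. We count $\emptyset$ and $\mathbb R^d$ as half-spaces.

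Let $\mathcal A(S)$ be the family of all sets $\bigcup_\Pi(\Pi\cap H_\Pi)$, with one open half-space $H_\Pi$ for each piece $\Pi$ of $S$.

The next lemma says that the set where one spline density exceeds another is simple with respect to *both* partitions.

**Lemma 6.** *Let $S,S'\in\mathcal M$ and $A=\{x\ne0:g_S(x)>g_{S'}(x)\}$.*

*(a) $A$ misses the pieces $\Pi_{N+1}$ of $S$. For every other piece $\Pi$ of $S$, we have $A\cap\Pi=B(\Pi,a')$, where $a'$ is the window of $S'$ at the attached cell.*

*(b) $A\in\mathcal A(S')$.*

*Proof.* We have $A=\{b_S<b_{S'}\}$.

(a) If $b_S(x)=T$, then $x\notin A$. Otherwise, by the definition of $b_{S'}$, we have $b_S(x)<b_{S'}(x)$ exactly when $S'(w,b_S(x))>s$. On the attached cell, $S'=L_{a'}$.

(b) If $b_{S'}(x)=-T$, then $x\notin A$. Otherwise, $x\in A$ exactly when $S(w,b)\le s$ for some $b\in[-T,b_{S'}(x))$. As $S$ is continuous and strictly decreasing in $b$, this means $S(w,b_{S'}(x))<s$. On a piece of $S'$, the point $(w,b_{S'}(x))$ stays in one cell, and $S$ is affine there. By linearity, the condition defines an open half-space. ∎

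The following bound resembles an approximate source condition.

**Lemma 7.** *The pieces of $S^*$ satisfy $\sum_\Pi\sqrt{f(\Pi)}\le Ch^{-d/2}$.*

*Proof.* Give $\Pi_k$ the weight $u(\Pi_k)=1+|z_k|$ for $1\le k\le N$, and give $\Pi_0$ and $\Pi_{N+1}$ the weight $1+T$. Summing over all sectors,
$$\sum_\Pi u(\Pi)^{-3/2}\le Ch^{1-d}\Bigl(2+d\sum_{j\in\mathbb Z}(1+|j|h)^{-3/2}\Bigr)\le Ch^{-d}.$$
On $\Pi$ we have $u(\Pi)\le2+|b_{S^*}|$. Hence
$$\sum_\Pi u(\Pi)^{3/2}f(\Pi)\le\int(2+|b_{S^*}|)^{3/2}g^*+(1+T)^{3/2}\|f-g^*\|_1\le C.$$
The last step uses Lemma 4(a) with $d\ge2>3/2$, and Lemma 5. The Cauchy–Schwarz inequality completes the proof. ∎

## 4. The estimator in a known position

Let $P_n$ be the empirical measure of the sample. For $S\in\mathcal M$, define the residual
$$R(S)=\sum_{\text{sectors}}\ \sum_{k=0}^N\ \max_{a'}\ \bigl[g_S(B(\Pi_k,a'))-P_n(B(\Pi_k,a'))\bigr].$$
Here $\Pi_k$ are the pieces of $S$, and $a'$ ranges over the windows of the attached cell.

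Round each piece's mass $g_S(\Pi)$ down to a multiple of $h^2/M$, and let $\mu(S)$ be the sum of the rounded masses. Then $0\le\int g_S-\mu(S)\le h^2$. Define
$$\hat S\in\arg\min\{R(S):S\in\mathcal M,\ \mu(S)\ge1-(C_1+1)h^2\},\qquad \tilde f=g_{\hat S}\Big/\!\int g_{\hat S}. \tag{5}$$
The spline $S^*$ of Lemma 5 is feasible. The feasible set does not depend on the data. It is always nonempty, since $\mathcal C(\beta)$ contains the uniform density on $[-1,1]^d$.

**Proposition 8.** *Let $f\in\mathcal C(\beta)$ and $\eta=\mathrm{TV}(P,f)$. With probability at least $1-2\exp(-2n^{d/(d+4)})$,*
$$\mathrm{TV}(\tilde f,f)\le2\eta+Ch^2.$$

*Proof.* **Deterministic step.** Put $\hat g=g_{\hat S}$ and
$$\rho=\sup_{A\in\mathcal A(S^*)}|P_n(A)-g^*(A)|.$$
The maximizing test sets in $R(S^*)$ are disjoint, and their union belongs to $\mathcal A(S^*)$. Hence $R(\hat S)\le R(S^*)\le\rho$.

Let $A=\{\hat g>g^*\}$. Lemma 6(a) gives $\hat g(A)-P_n(A)\le R(\hat S)$. Lemma 6(b) gives $P_n(A)-g^*(A)\le\rho$. Adding these,
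$$\int(\hat g-g^*)_+\le2\rho.$$
The mass constraint gives $\int(\tilde f-\hat g)_+=(1-\int\hat g)_+\le Ch^2$. Therefore
$$\mathrm{TV}(\tilde f,f)=\int(\tilde f-f)_+\le Ch^2+2\rho+\|g^*-f\|_1\le2\rho+Ch^2. \tag{6}$$

**Stochastic step.** Couple the samples $X_i\sim P$ with $Y_i\sim f$ so that the pairs are independent and $\Pr(X_i\ne Y_i)=\eta$. Let $F_n$ be the empirical measure of the $Y_i$, and put
$$\zeta=\sup_{A\in\mathcal A(S^*)}|F_n(A)-f(A)|.$$
Then
$$\rho\le\tfrac1n\#\{i:X_i\ne Y_i\}+\zeta+C_1h^2. \tag{7}$$

We use the Vapnik–Chervonenkis inequality [DL]: for $j$ independent samples from any distribution on $\mathbb R^d$, the expected supremum over half-spaces of the empirical deviation is at most $C/\sqrt j$.

The pieces of $S^*$ are not random. Fix a piece $\Pi$ with $f(\Pi)>0$, and let $J$ be the number of $Y_i$ in it. Conditionally on $J$, apply the inequality to $f$ conditioned on $\Pi$. This gives
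$$\mathbb E\sup_H|F_n(\Pi\cap H)-f(\Pi\cap H)|\le\frac{C\,\mathbb E\sqrt J}{n}+\mathbb E\Bigl|\frac Jn-f(\Pi)\Bigr|\le C\sqrt{\frac{f(\Pi)}n}.$$
Pieces with $f(\Pi)=0$ contribute nothing. Summing over pieces and using Lemma 7 and $n\ge h^{-d-4}$,
$$\mathbb E\zeta\le C(nh^d)^{-1/2}\le Ch^2.$$

Changing one $Y_i$ changes $\zeta$ by at most $1/n$. By McDiarmid's inequality, $\zeta\le\mathbb E\zeta+h^2$ except with probability $e^{-2nh^4}$. By Hoeffding's inequality, the first term in (7) is at most $\eta+h^2$, with the same bound on the failure probability. Since $nh^4\ge n^{d/(d+4)}$, the claim follows from (6) and (7). ∎

## 5. Computation

**Proposition 9.** *Problem (5) can be solved exactly in $O(n^3)$ operations.*

*Proof.* By locality, $R(S)$ and $\mu(S)$ are sums over cells of terms that depend only on that cell's window. We first tabulate these terms.

If $B$ is a piece or a test set on which the density is $\ell^{-D}$, then
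$$\int_B\ell^{-D}\,dx=D\cdot\operatorname{vol}\{(\lambda x,\lambda):x\in B,\ \lambda>0,\ \lambda\ell(x)\le1\}.$$
Up to a null set, the set on the right is a polyhedron in $\mathbb R^D$ with $O(1)$ facets. It is bounded by (3), whose proof on a piece uses only that piece's window. So the integral takes $O(1)$ operations.

Assign the samples to sectors, and let $n_\omega$ be the number in the sector of $\omega$. Computing $P_n(B)$ takes $O(1+n_\omega)$ operations. A sector has $O(h^{-2})$ cells, and each cell has $O(h^{-2d-6})$ pairs $(a,a')$ of windows. The table therefore costs
$$O\Bigl(h^{-2d-8}\sum_\omega(1+n_\omega)\Bigr)=O(n^3).$$

Now process the cells in order, one sector after another. A state consists of the current cell, its window, and the rounded mass accumulated so far, capped at $1$. For each state, store the least accumulated residual and a back-pointer.

Within a sector, the next window shares $d$ entries with the current one, so there are $O(h^{-1})$ transitions per state. At the end of a sector, minimize over the last window for each value of the mass, and start the next sector with any window. At the very end, choose the best state that satisfies the mass constraint. Paths correspond exactly to elements of $\mathcal M$, so this solves (5).

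There are $O(h^{-d-1})$ cells, $O(h^{-d-3})$ windows per cell, and $O(M/h^2)=O(h^{-d-3})$ mass values. The dynamic program thus costs $O(h^{-3d-8})=O(n^3)$. ∎

## 6. Unknown position: proof of Theorem 1

Let $f\in\mathcal C$ and $\eta=\mathrm{TV}(P,f)$. The theorem is trivial for $\eta\ge1/2$, so assume $\eta<1/2$.

We find coordinates from a few samples. When $\eta$ is small, they can be verified from the data, and Proposition 8 applies. When $\eta$ exceeds a constant, a coarse histogram is accurate enough.

### Candidate coordinates

Fix a simplex $\Sigma\supset[-2,2]^d$. An affinely independent $D$-tuple of points defines a **frame**: the affine map $\Phi$ sending the vertices of $\Sigma$ to those points.

**Lemma 10.** *There is $\beta=\beta(d)\in(0,2^{-d}]$ such that, with probability at least $4^{-D}$, a tuple of $D$ independent samples from $P$ defines a frame with $f_\Phi\ge4\beta$ on $[-2,2]^d$.*

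*Proof.* The statement is affine invariant. By Lemma 3, we may assume $f(x)\le C(1+|x|)^{-D}$ with $C=C(d)$. So there are $y,t>0$, depending only on $d$, such that $f(\{f<y\})\le1/8$ and the Euclidean $t$-neighbourhood of every hyperplane has $f$-mass at most $1/8$.

Draw the points in turn. Before each draw, choose a hyperplane containing the earlier points. With conditional probability at least $3/4-\eta\ge1/4$, the new point lies in $\{f\ge y\}$ and is at distance at least $t$ from that hyperplane.

If this happens $D$ times, the points span a simplex of volume at least $t^d/d!$. On that simplex $f\ge y$, because the superlevel sets of $f$ are convex. Hence $f_\Phi\ge yt^d/(d!\operatorname{vol}\Sigma)$ on $\Sigma$. ∎

Fix this $\beta$, and put $\kappa=\beta/16$.

**Lemma 11.** *There is a finite cubical grid on a box $[-r,r]^d$, depending only on $d$, with the following property. Every $g\in\mathcal C(\beta)$ is within $\kappa/2$ in $L^1$ of a function that is constant on each grid cube and zero outside the box.*

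*Proof.* By Lemma 3(b), $g\le C$, and we can choose $r$ so that $g$ has mass at most $\kappa/4$ outside the box. On each cube of a grid of mesh $\tau\le1$, replace $g$ by its infimum.

For each $y>0$, the cubes meeting both $\{g>y\}$ and its complement lie within distance $\tau\sqrt d$ of the boundary of a convex subset of the box. Their total volume is at most $C(d,r)\tau$. Integrating over $0<y<\sup g$ bounds the error inside the box by $C\tau$. Choose $\tau$ small enough. ∎

### The algorithm

Let $m=\lceil\log^2n\rceil$.

1. Use the first $Dm$ samples to form $m$ disjoint tuples, and list the frames they define. Let $P'$ be the empirical measure of the remaining $n'\ge n/2$ samples.
2. The *corner cubes* are the $2^d$ products of $d$ intervals, each equal to $[1,2]$ or $[-2,-1]$. Accept a frame $\Phi$ if $P'(\Phi Q)\ge3\beta$ for every corner cube $Q$.
3. If some frame is accepted, take the first one. Apply (5) to the remaining samples in its coordinates, and transform the result back. Call it $\tilde f$.
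4. Map the hyperplanes of the grid in Lemma 11 by every listed frame. The resulting $O(m)$ hyperplanes partition $\mathbb R^d$ into $O(m^d)$ convex regions, with each hyperplane assigned to one of its sides. For a measure $\nu$, let $\Lambda\nu$ spread the $\nu$-mass of each region uniformly over that region. For a region of zero or infinite volume, spread its mass over $[0,1]^d$ instead. Put $q=\Lambda P'$.
5. If no frame was accepted, output $q$. Otherwise estimate
$$\mathrm{TV}(\tilde f,q)=\mathbb E_{Z\sim q}\bigl(1-\tilde f(Z)/q(Z)\bigr)_+$$
from $n$ simulated draws of $Z$. Output $\tilde f$ if the estimate is at most $6\kappa$, and $q$ otherwise.

In fixed dimension, the regions can be constructed and triangulated in time polynomial in $m$, which also lets us sample from $q$. Evaluating $\tilde f$ takes $O(M)=O(n)$ operations. By Proposition 9, the total cost is $O(n^3)$.

### Correctness

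The following four statements hold together, except with probability $o(1/n)$, uniformly in $P$ and $f$.

* **(E1)** Some listed frame satisfies $f_\Phi\ge4\beta$ on $[-2,2]^d$. By Lemma 10, this fails with probability at most $(1-4^{-D})^m$.
* **(E2)** We have $|P'(A)-P(A)|\le n^{-1/3}$ whenever $A$ is a region or the image of a corner cube under a listed frame. Given the frames, these are $O(m^d)$ fixed sets, so Hoeffding's inequality applies.
* **(E3)** For every listed frame with $f_\Phi\in\mathcal C(\beta)$, the estimator (5) in that frame is within $2\eta+Cn^{-2/(d+4)}$ of $f$. Condition on the frames, and use Proposition 8 and a union bound.
* **(E4)** The estimate in step 5, if computed, has error at most $\kappa$. This is again Hoeffding's inequality.

Assume all four.

*The histogram.* The operator $\Lambda$ is a Markov kernel, so it contracts total variation. In the frame given by (E1), the step function of Lemma 11 is fixed by $\Lambda$. Hence $\mathrm{TV}(\Lambda f,f)\le\kappa/2$. By (E2), $\mathrm{TV}(\Lambda P',\Lambda P)\le Cm^dn^{-1/3}\le\kappa/2$. Since $\mathrm{TV}(\Lambda P,\Lambda f)\le\eta$,
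$$\mathrm{TV}(q,f)\le\eta+\kappa. \tag{8}$$

*The frames.* Suppose $\eta\le8\kappa=\beta/2$. By (E2), $|P'(\Phi Q)-f_\Phi(Q)|\le\beta$ for all listed frames and all corner cubes. So the frame in (E1) is accepted.

Conversely, if $\Phi$ is accepted, each corner cube has $f_\Phi$-mass at least $2\beta$, and so contains a point where $f_\Phi\ge\beta$. The convex hull of these $2^d$ points contains $[-1,1]^d$: for any vector $\theta$, the point whose signs match those of $\theta$ has inner product at least $\|\theta\|_1$ with it. Thus $f_\Phi\in\mathcal C(\beta)$. By (E3),
$$\eta\le8\kappa\quad\Longrightarrow\quad\tilde f\text{ is defined and }\ \mathrm{TV}(\tilde f,f)\le2\eta+Cn^{-2/(d+4)}. \tag{9}$$

*If the output is $\tilde f$.* For $\eta\le8\kappa$, use (9). For $\eta>8\kappa$, step 5 and (E4) give $\mathrm{TV}(\tilde f,q)\le7\kappa$. By (8),
$$\mathrm{TV}(\tilde f,f)\le\eta+8\kappa\le2\eta.$$

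*If the output is $q$.* Suppose $\eta<\kappa$. Then (8) and (9) show that $\tilde f$ is defined and that $\mathrm{TV}(\tilde f,q)\le5\kappa$ for large $n$. By (E4), step 5 would have output $\tilde f$. Hence $\eta\ge\kappa$, and (8) gives $\mathrm{TV}(q,f)\le2\eta$.

In every case the output satisfies the bound in Theorem 1. ∎
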